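\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{mydef}{Definition}[section]
\newtheorem{mythm}[mydef]{Theorem}
\newtheorem{mypp}[mydef]{Proposition}
\newtheorem{mycor}[mydef]{Corollary}
\newtheorem{mylem}[mydef]{Lemma}
\newtheorem{myrem}[mydef]{Remark}
\newtheorem{mynots}[mydef]{Notations}
\newtheorem{myhyp}[mydef]{Hypotheses}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\nag}{\nabla^{\gamma}}
\newcommand{\rp}{\mathrm{p}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\rG}{\mathrm{G}}
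\newcommand{\app}{\mathrm{app}}
\newcommand{\uz}{\underline{\zeta}}
\DeclareMathOperator{\ad}{ad}

\title{Rigorous justification of long wave models for three-dimensional water waves over a rough periodic bottom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Long gravity waves over a doubly periodic bottom, whose period and height are both comparable to the depth, are expected to obey homogenized Boussinesq and Kadomtsev--Petviashvili equations. Models of this kind were derived formally by Craig, Guyenne, Nicholls and Sulem in 2005. We prove that such models describe exact solutions of the three-dimensional water waves equations on their whole natural time scale. There is no surface tension, and the bottom may be large and discontinuous. Both results follow from the justification of a Hamiltonian full dispersion model, whose dispersion relation for long waves is the first Bloch band. The long time stability comes from the almost conservation of the wave action.
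\end{abstract}

\section{Introduction}
\subsection{Motivations}

This paper is about long surface waves over a periodic bottom which varies by an amount comparable to the depth, over distances comparable to the depth. The speed, the dispersion and the nonlinearity of the waves are then given by cell problems. Rosales and Papanicolaou \cite{RP} formally derived a Korteweg--de Vries equation in this setting. Craig, Guyenne, Nicholls and Sulem \cite{CGNS} extended the derivation to three-dimensional flows, and obtained Boussinesq and Kadomtsev--Petviashvili (KP) models.

The lack of error estimates for such models is pointed out in \cite{BCDGS}. The justifications of \cite{AL,WWP} concern bottoms which vary on the scale of the wavelength, and reach the long time scale when these variations are small. Long time existence over a large bathymetry is proved in \cite{MG} with surface tension and in \cite{FM} without it, but as far as we know these results do not reach oscillations on the scale of the depth. For oscillating bottoms there are consistency results \cite{CLS,GL}, and approximation theorems for model equations in one space dimension \cite{BDS,BCS}. The linear shallow water limit over a discontinuous bottom is studied in \cite{Paulsen}. We know of no convergence result for the three-dimensional models of \cite{CGNS}.

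We prove such a result here. Our starting point is the method by which Emerald \cite{Emerald} derived full dispersion models over a flat bottom. He solves exactly the part of the Laplace problem which does not involve the surface elevation, expands only the rest, and inserts the resulting potential in the Hamiltonian. Every error then carries a factor of the amplitude. We do the same with the first Bloch wave of the periodic domain in place of the harmonic extension to the flat strip. The factor gained allows us to iterate the construction to any order on the long time scale.

The main difficulty is the stability of these approximate solutions. The velocity of a long wave oscillates with the bottom at leading order, so its gradient is as large as the velocity itself. The usual energy estimates therefore stop long before the time scale of the models. We overcome this by estimating the wave action rather than the energy.

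\subsection{Justification problem}

We choose units in which gravity and the minimal depth at rest are equal to one.

\begin{myhyp}\label{hypbottom}
The bottom is $z=-h(x)$, $x\in\R^2$. The function $h$ is lower semicontinuous, periodic with respect to a lattice $\mathcal L$, and $1\le h\le h_{\max}<\infty$. We write $\T=\R^2/\mathcal L$, and $\langle\cdot\rangle$ is the mean value on $\T$.
\end{myhyp}

Steps, blocks and thin submerged walls are allowed. The water waves equations for the elevation $\zeta$ and the surface potential $\psi$ are
\begin{align}\label{WW}
\begin{cases}
\partial_t\zeta-\G[\zeta]\psi=0,\\
\partial_t\psi+\zeta+\frac12|\nabla\psi|^2-\frac12(1+|\nabla\zeta|^2)B^2=0.
\end{cases}
\end{align}
We abbreviate them as $\cP(U)=0$, with $U=(\zeta,\psi)$. Here
\begin{itemize}
\item The Dirichlet-to-Neumann operator $\G[\zeta]$ is the symmetric operator such that $\int\psi\,\G[\zeta]\psi$ is the minimum of $\int_{-h<z<\zeta}|\nabla_{x,z}\phi|^2$ over all $\phi$ equal to $\psi$ on the surface. We set $\G_0=\G[0]$.
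\item $B=\dfrac{\G[\zeta]\psi+\nabla\zeta\cdot\nabla\psi}{1+|\nabla\zeta|^2}$ and $V=\nabla\psi-B\nabla\zeta$ are the vertical and horizontal velocities at the surface.
\end{itemize}
The waves have amplitude $\epsilon$, length $\mu^{-1/2}$ in the direction $x_1$, and length $\mu^{-1/2}\gamma^{-1}$ in the direction $x_2$. We fix any $k_0\ge1$ and work in the regime
\[
\mathcal A=\{(\epsilon,\mu,\gamma):\ 0<\mu\le\tfrac12,\quad \mu^{k_0}\le\epsilon\le\mu,\quad \sqrt\mu\le\gamma\le1\}.
\]

\begin{mynots}\label{nots}
\begin{itemize}
\item We set $\delta=\sqrt\mu$ and $\nu=\epsilon\delta$. The slow variables are $\tau=\delta t$ and $X=(\delta x_1,\delta\gamma x_2)$. We write $\nag=(\partial_1^\gamma,\partial_2^\gamma)=(\partial_{X_1},\gamma\partial_{X_2})$, $D^\gamma=-i\nag$ and $D=-i\nabla$.
\item $\dot H^s$ is the space of functions modulo constants with norm $|\nabla\psi|_{H^{s-1}}$. We write $|\cdot|_{s,\infty}$ for the norm of $W^{s,\infty}$.
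\item A profile is a function $f(\tau,X,\theta)$ on $[0,T/\epsilon]\times\R^2\times\T$, depending on the parameters. We write $f=O(\varsigma)$ if, for all $j$ and $s$, $\varsigma^{-1}\partial_\tau^jf$ is bounded in $H^s(\R^2\times\T)$ uniformly in $\tau$ and in the parameters. We set $f^\sharp(t,x)=f(\tau,X,x)$.
\item If $m_\ell$ is a function or an operator on $\T$ depending on $\ell\in\R^2$, the upright letter $\mathrm m$ is the operator on profiles obtained by putting $\ell=\delta D^\gamma$.
\item Constants, including those hidden in $\lesssim$, never depend on $(\epsilon,\mu,\gamma)$.
\end{itemize}
\end{mynots}

The coefficients of the model come from the linear problem. The next definition is justified by lemma \ref{bloch}.

\begin{mydef}\label{defbloch}
Let $G(\ell)$ be the operator on $L^2(\T)$ defined like $\G_0$, on one periodicity cell, with $\nabla$ replaced by $\nabla+i\ell$. For $|\ell|\le\ell_0$ small, let $\lambda(\ell)$ be its lowest eigenvalue, and $p_\ell$ the eigenfunction with $\langle|p_\ell|^2\rangle=1$ and $\langle p_\ell\rangle>0$. By Taylor's formula with integral remainder we write
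\[
\lambda(\ell)=\ell\cdot A(\ell)\ell,\qquad p_\ell=1+i\ell\cdot\chi_\ell .
\]
We define the matrix $E_\ell(\theta)$ by $E_\ell w=w+(\nabla_\theta+i\ell)(\chi_\ell\cdot w)$, $w\in\mathbb C^2$. For $|\ell|>\ell_0$ we set $A(\ell)=A(0)$, $p_\ell=1$, $\chi_\ell=0$ and $E_\ell=I$.

Let $A_0=A(0)$, $\chi_0=(\chi^1,\chi^2)$ and $E_\ell=E_0+i\sum_j\ell_jE^j+O(|\ell|^2)$. We set
\[
\beta=\langle E_0^TE_0\rangle,\qquad \kappa^j=\langle E_0^TE^j-\chi^jE_0^TE_0\rangle,\qquad N(\ell)=\tfrac12\beta+i\sum_{j=1}^2\kappa^j\tanh\ell_j .
\]
\end{mydef}

The full dispersion model has unknown $W=(\eta,w)(\tau,X)$, where $w=\nag\overline\psi$ for some $\overline\psi$. It reads
\begin{align}\label{WB}
\begin{cases}
\partial_\tau\eta+\nag\cdot\big(\rA w+\epsilon\,\eta\,\rN w+\epsilon\,\rN^*(\eta w)\big)=0,\\
\partial_\tau w+\nag\big(\eta+\epsilon\,w\cdot\rN w\big)=0.
\end{cases}
\end{align}
For a flat bottom $\lambda(\ell)=|\ell|\tanh|\ell|$ and $N=\frac12I$, and \eqref{WB} is a Whitham--Boussinesq system.

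\begin{mydef}\label{admissible}
Let $T>0$. A real family $W=(\eta,\nag\overline\psi)$, indexed by a subset of $\mathcal A$ and defined for $\tau\in[0,T/\epsilon]$, is admissible if
\begin{itemize}
\item[(i)] $W=O(1)$, and $W$ solves \eqref{WB} up to a remainder $O(\mu\epsilon)$;
\item[(ii)] either $\gamma=1$, or $(\mu+|D^\gamma|)^{-1}W(0)$ is bounded in $L^2$.
\end{itemize}
\end{mydef}

By lemma \ref{model}, any data bounded in all Sobolev spaces and satisfying (ii) generate an admissible family, for some $T>0$ and $\mu$ small. Here is the main result.

\begin{mythm}\label{main}
Assume hypotheses \ref{hypbottom}. Let $W=(\eta,w)$ be admissible and let $s\in\mathbb N$. There exist $\mu_0,C>0$ and $n\in\mathbb N$ such that, for $\mu\le\mu_0$, the water waves equations \eqref{WW} have a solution
\[
U=(\zeta,\psi)\in C^2\Big(\Big[0,\frac{T}{\epsilon\sqrt\mu}\Big];H^{s+2}\times\dot H^{s+3}\Big)
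\]
which satisfies, on this whole interval,
\begin{align}\label{error}
\big|\epsilon^{-1}\zeta-(\rp\eta)^\sharp\big|_{s,\infty}+\big|\epsilon^{-1}\nabla\psi-(\rE w)^\sharp\big|_{s,\infty}\le C\mu .
\end{align}
Moreover, every initial datum in $H^\infty\times\dot H^\infty$ at distance at most $\mu^n$ from $U(0)$ in $H^n\times\dot H^{n+1}$ generates a solution with the same properties.
\end{mythm}

In \eqref{error} one may replace $\rp\eta$ by $\eta+\delta\chi_0\cdot\nag\eta$, and $\rE w$ by $E_0w+\delta\sum_jE^j\partial_j^\gamma w$.

We deduce the validity of the classical models. Let $A_2$ be the quadratic term in the Taylor expansion of $A$. The homogenized Boussinesq system is \eqref{WB} with $\epsilon=\mu$ and
\begin{align}\label{Bouss}
\rA\ \text{ replaced by }\ A_0+\mu A_2(D^\gamma),\qquad \rN\ \text{ replaced by }\ \tfrac12\beta+\sqrt\mu\sum_j\kappa^j\partial^\gamma_j .
\end{align}

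\begin{mycor}\label{corB}
Let $\epsilon=\mu$. The conclusion of theorem \ref{main} holds for every family $W=(\eta,\nag\overline\psi)=O(1)$ which satisfies (ii) and solves the homogenized Boussinesq system up to $O(\mu^2)$.
\end{mycor}

The relative error $O(\mu)$ at the final time is the same as for a flat bottom \cite{AL,WWP}.

Next, set $c=\sqrt{(A_0)_{11}}$ and $c'=(A_0)_{12}/c$, and define $b$ by $\lambda(\ell_1,0)=c^2\ell_1^2-b\ell_1^4+O(\ell_1^6)$. The homogenized KP equation for $\alpha(S,X)$ is
\begin{align}\label{KP}
\partial_S\alpha+\frac{3\beta_{11}}{2c}\,\alpha\,\partial_{X_1}\alpha+\frac{b}{2c}\,\partial_{X_1}^3\alpha+\frac{\det A_0}{2c^3}\,\partial_{X_1}^{-1}\partial_{X_2}^2\alpha=0 .
\end{align}

\begin{mycor}\label{corKP}
Let $T>0$ and let $\alpha\in C([0,T];\partial_{X_1}H^\infty(\R^2))$ solve \eqref{KP}. For $\mu$ small there are solutions $(\zeta^\mu,\psi^\mu)$ of \eqref{WW} on $[0,T\mu^{-3/2}]$ such that
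\[
\lim_{\mu\to0}\ \sup_{t,x}\Big|\mu^{-1}\zeta^\mu(t,x)-\alpha\big(\mu^{3/2}t,\ \sqrt\mu\,(x_1-ct),\ \mu(x_2-c't)\big)\Big|=0 .
\]
\end{mycor}

\begin{myrem}
\begin{itemize}
\item The lattice is arbitrary, so the direction of propagation need not be related to the bottom. Neither $T$ nor the profiles have to be small.
\item When $\epsilon\ll\mu$ the error in theorem \ref{main} is still $O(\mu)$ at $\tau=T/\epsilon$. The truncation \eqref{Bouss} would add a phase error of order $\mu^2\tau$.
\item The results are for well-prepared data, which carry the correctors built in section \ref{secderiv}. The proof uses the bound $\epsilon\ge\mu^{k_0}$, but $k_0$ is arbitrary.
\end{itemize}
\end{myrem}

\subsection{Outline}

In section \ref{secderiv} we derive \eqref{WB} and construct approximate solutions of \eqref{WW} of any order.

In section \ref{seclin} we estimate the linearized equations up to the time $T/\nu$. The conservation of wave action is a classical principle for short wavetrains in slowly varying media \cite{BG}. We prove a version valid at all frequencies, for a current which varies slowly in time only. To do so we correct the action by a normal form, in the spirit of modified energy methods \cite{HITW}.

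In section \ref{secNM} we prove theorem \ref{main} by a Nash--Moser iteration. Such schemes were used for water waves in \cite{LannesJAMS,AL}. Ours follows \cite{SR}, and an accurate first approximation compensates for large constants, as in \cite{TZ}.

In section \ref{secother} we prove the two corollaries. The appendix contains the estimates on $\G[\zeta]$.

\section{Derivation and consistency of the full dispersion model}\label{secderiv}

\subsection{Formal construction}

We first collect the properties of the Bloch waves.

\begin{mylem}\label{bloch}
There is $\ell_0>0$ such that the following holds for $|\ell|\le\ell_0$. The eigenvalue $\lambda(\ell)$ is simple, and $G(\ell)$ has a uniformly bounded inverse on $p_\ell^\perp\cap H^s(\T)$ for every $s\ge0$. The maps $\ell\mapsto\lambda(\ell)$ and $\ell\mapsto p_\ell\in H^s(\T)$ are analytic, and
\[
\lambda(0)=0,\quad p_0=1,\quad \lambda(-\ell)=\lambda(\ell),\quad p_{-\ell}=\overline{p_\ell},\quad A(\ell)\ge\tfrac12 I.
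\]
Moreover $\G_0f^\sharp=(\rG f)^\sharp$ and $\nabla f^\sharp=(\nabla^\delta f)^\sharp$, where $\nabla^\delta=\nabla_\theta+\delta\nag$.
\end{mylem}

\begin{proof}
The Dirichlet form of the cell is polynomial in $\ell$. By the Poincar\'e inequality in $z$, it is coercive on functions vanishing at $z=0$. Hence $G(\ell)$ is analytic in $\ell$. As in lemma \ref{flat}, the operator $G(\ell)-|D+\ell|\tanh|D+\ell|$ is nonnegative and regularizing. So $G(\ell)$ is elliptic, self-adjoint with domain $H^1(\T)$, and has compact resolvent.

The kernel of $G(0)$ consists of the constants, and analytic perturbation theory \cite[Chapter VII]{Kato} applies. The symmetries follow by complex conjugation. The bound $\lambda(\ell)\ge|\ell|\tanh|\ell|$ gives $A_0\ge I$.

Finally, $f^\sharp$ is a superposition of functions $e^{i\ell\cdot x}g(x)$ with $g$ periodic. Its harmonic extension is the superposition of the corresponding solutions of the cell problems.
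\end{proof}

For $k$ in the dual lattice, $G(\ell+k)=e^{-ik\cdot\theta}G(\ell)e^{ik\cdot\theta}$, so $\rG$ preserves the class $O(1)$. So do $\rp$, $\rE$, $\rA$, $\rN$ and their adjoints. The adjoints $\rp^*$ and $\rE^*$ have symbols $f\mapsto\langle\overline{p_\ell}f\rangle$ and $F\mapsto\langle\overline{E_\ell}^TF\rangle$. All these operators are real.

The part of an $O(1)$ profile with frequencies $|\delta D^\gamma|>\ell_0$ is $O(\delta^j)$ for every $j$. We omit such terms throughout this section. Since $(\nabla_\theta+i\ell)p_\ell=E_\ell\, i\ell$, we have for $w=\nag\overline\psi$
\begin{align}\label{ident}
\begin{aligned}
\nabla^\delta(\delta^{-1}\rp\overline\psi)&=\rE w,\qquad&
\rG(\delta^{-1}\rp\overline\psi)&=-\delta\,\rp\,\nag\cdot\rA w,\\
\rp^*\nabla^\delta\cdot F&=\delta\,\nag\cdot\rE^*F,\qquad&
\rp^*\rG f&=-\mu\,\nag\cdot\rA\nag\rp^*f .
\end{aligned}
\end{align}

By \eqref{shape}, the Hamiltonian of \eqref{WW} is, up to quartic terms,
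\[
\frac12\int\zeta^2+\psi\,\G_0\psi+\zeta\big(|\nabla\psi|^2-(\G_0\psi)^2\big).
\]
Following \cite{Emerald}, we insert the exact linear waves $\zeta=\epsilon\rp\eta$ and $\psi=\epsilon\delta^{-1}\rp\overline\psi$, and we expand only the cubic term. By \eqref{ident} the term $(\G_0\psi)^2$ is smaller by a factor $\mu$. After averaging in $\theta$, the cubic term is therefore
\[
\mathfrak h(W)=\frac12\int\big\langle(\rp\eta)|\rE w|^2\big\rangle\,dX .
\]
We expand $\rp$ and $\rE$ to first order in $\delta$ and integrate by parts the term containing $\nag\eta$. This gives $\int\eta\,w\cdot(\frac12\beta+\delta\sum_j\kappa^j\partial_j^\gamma)w$, and leads to the Hamiltonian
\[
H(W)=\frac12\int(\eta^2+w\cdot\rA w)\,dX+\epsilon\int\eta\,w\cdot\rN w\,dX .
\]
We write its $L^2$ gradient as $\cH_0W+\epsilon Q(W,W)$, where $\cH_0W=(\eta,\rA w)$ and $Q$ is symmetric and bilinear. With the skew-adjoint operator $\cJ(\eta,w)=(\nag\cdot w,\nag\eta)$, system \eqref{WB} is
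\[
\partial_\tau W+\cJ\big(\cH_0W+\epsilon Q(W,W)\big)=0 .
\]
The same expansion, applied to the gradient of $\mathfrak h$, gives the rigorous identity
\begin{align}\label{gradh}
\Big(\tfrac12\rp^*|\rE w|^2,\ \rE^*\big((\rp\eta)\rE w\big)\Big)=Q(W,W)+\mu Q'(W,W),
\end{align}
where $Q'$ is bilinear and preserves the class $O(1)$.

\subsection{Energy estimates for the model}

Let $\cH(W)=\cH_0+2\epsilon Q(W,\cdot)$ be the Hessian of $H$.

\begin{mylem}\label{model}
The following holds for $\epsilon$ small.
\begin{enumerate}
\item Data bounded in every $H^s$ generate a solution $W=O(1)$ of \eqref{WB} for some $T>0$. It continues as an $O(1)$ solution to any interval $[0,T/\epsilon]$ on which it stays bounded in $H^3$.
\item If $W=O(1)$ and $g=O(\epsilon)$, the solution of $\partial_\tau W'+\cJ\cH(W)W'=g$, $W'(0)=0$, is $O(1)$.
\item Let $W$ solve \eqref{WB}, and let $\widetilde W$ be bounded in $H^4$ and solve \eqref{WB} with remainder $g$. As long as $\tau\le T/\epsilon$ and $|W-\widetilde W|_{H^3}\le1$,
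\[
|W-\widetilde W|_{H^3}\lesssim|(W-\widetilde W)(0)|_{H^3}+\epsilon^{-1}\sup_\tau|g|_{H^3}.
\]
\end{enumerate}
\end{mylem}

\begin{proof}
The operator $\cH(W)$ is symmetric, bounded and uniformly positive on $L^2$. Its time derivative has norm at most $C\epsilon|\partial_\tau W|_{H^2}$. Since $\cJ$ is skew-adjoint, any solution of $\partial_\tau v+\cJ\cH(W)v=r$ satisfies
\[
\frac{d}{d\tau}(\cH(W)v,v)\lesssim\epsilon|v|_2^2+|r|_2|v|_2 .
\]
We apply this to the derivatives of order at most $s$ of $W$, of $W'$, and (with $s=3$) of $W-\widetilde W$. The multipliers in $Q$ commute with derivatives and are bounded on Sobolev spaces. By the Leibniz rule and the Gagliardo--Nirenberg inequalities, $|r|_2$ is bounded in the three cases by a constant times
\[
\epsilon|W|_{H^3}|W|_{H^s},\qquad \epsilon|W'|_{H^s}+|g|_{H^s},\qquad \epsilon|W-\widetilde W|_{H^3}+|g|_{H^3}.
\]
Gronwall's lemma gives the bounds, and time derivatives are read from the equations. Existence follows by truncating $\cJ$ to bounded frequencies, which leaves the estimates unchanged.
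\end{proof}

\subsection{Rigorous expansions}

We use the spaces
\[
X^s=H^{s-1/4}\times\dot H^{s+1/4},\qquad |U|_{X^s}=|\zeta|_{H^{s-1/4}}+|\nabla\psi|_{H^{s-3/4}} .
\]
If $f=O(1)$, the Sobolev embedding and the bound $\gamma\ge\delta$ give
\begin{align}\label{restr}
|\partial_t^jf^\sharp|_{s,\infty}\lesssim\delta^j,\qquad |\partial_t^jf^\sharp|_{H^s}\lesssim\delta^{j-3/2}.
\end{align}

\begin{mypp}\label{approx}
Let $W=(\eta,w)$ be admissible and $n\in\mathbb N$. There is $U_\app$ on $[0,T/\nu]$ with
\[
\zeta_\app=\epsilon\big(\rp\eta+O(\mu)\big)^\sharp,\qquad \nabla\psi_\app=\epsilon\big(\rE w+O(\mu)\big)^\sharp,
\]
such that $|\partial_t^j\cP(U_\app)|_{X^s}\lesssim\delta^n$ for $j=0,1$ and all $s$. Its velocities are
\[
B_\app=\epsilon\,O(1)^\sharp,\qquad V_\app=\epsilon\big(E_0w+O(\delta)\big)^\sharp,
\]
up to terms of size $\delta^n$ in $C^2([0,T/\nu];H^s)$ for all $s$.
\end{mypp}

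\begin{proof}
\underline{Step 1}: Reduction to a polynomial system. We look for $U_\app=\epsilon u^\sharp$, where
\[
u=(\rp\widetilde\eta,\ \delta^{-1}\rp\widetilde\psi)+\epsilon f,\qquad \widetilde W=(\widetilde\eta,\widetilde w)=(\widetilde\eta,\nag\widetilde\psi)=W+O(\mu),\qquad f=O(1),\quad\rp^*f=0 .
\]
By \eqref{restr}, $U_\app$ and its time derivatives have size at most $\epsilon\delta^{-3/2}\le\delta^{1/2}$ in every $X^s$. By lemma \ref{DN}, the maps $\cP$, $B$ and $V$ are smooth near $0$, with a finite loss of derivatives. We may therefore replace them by Taylor polynomials of high degree, with an error of size $\delta^n$.

Let $\G_j$, $B_j$, $V_j$ be the Taylor terms of degree $j$ in $\zeta$. Formula \eqref{shape} gives
\[
j\,\G_j\psi=-\sum_{i<j}\G_i(\zeta B_{j-1-i})-\nabla\cdot(\zeta V_{j-1}).
\]
By induction, $\G_j\psi$ has the form $\G_0F+\nabla\cdot F'$ for $j\ge1$. Here $F$ and $F'$, like $B_j$ and $V_j$, are built from $\zeta$, $\nabla\psi$ and $\G_0\psi$ by products and by applying $\nabla$ and $\G_0$. By lemma \ref{bloch} and \eqref{ident}, this gives the stated form of $B_\app$ and $V_\app$.

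It also shows that the truncated $\cP(U_\app)$ is $\epsilon\big(\delta\partial_\tau u+Lu+\epsilon\mathcal N\big)^\sharp$, where
\[
Lu=(-\rG u_2,\ u_1),\qquad \mathcal N=(\rG F_1+\nabla^\delta\cdot F_2,\ F_3).
\]
The $F_i$ are polynomials in $(\widetilde W,\epsilon f)$ which preserve the class $O(1)$. Up to terms with a factor $\epsilon$,
\[
F_1=u_1\rG u_2,\qquad F_2=u_1\nabla^\delta u_2,\qquad F_3=\tfrac12|\nabla^\delta u_2|^2-\tfrac12(\rG u_2)^2 .
\]

\underline{Step 2}: Splitting of the remainder. Define
\begin{align*}
R_{\rm slow}&=\partial_\tau\widetilde W+\cJ\Big(\cH_0\widetilde W+\epsilon\big(\rp^*F_3,\ \rE^*F_2-\delta\rA\nag\rp^*F_1\big)\Big),\\
R_{\rm fast}&=\delta\partial_\tau f+Lf+(1-\rp\rp^*)\mathcal N .
\end{align*}
We can write $R_{\rm slow}=(R_1,\nag R_2)$. By \eqref{ident},
\[
\delta\partial_\tau u+Lu+\epsilon\mathcal N=(\delta\rp R_1,\ \rp R_2)+\epsilon R_{\rm fast},\qquad \nabla^\delta\rp R_2=\delta\rE\nag R_2 .
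\]
So it suffices to make $R_{\rm slow}$ and $R_{\rm fast}$ of arbitrarily high order.

By \eqref{ident}, $\rG u_2$ carries a factor $\delta$. Using \eqref{gradh} and $\epsilon\le\mu$, we get
\begin{align}\label{Rslow}
R_{\rm slow}=\partial_\tau\widetilde W+\cJ\big(\cH_0\widetilde W+\epsilon Q(\widetilde W,\widetilde W)+\mu\epsilon\,Q''(\widetilde W,f)\big),
\end{align}
where the polynomial $Q''$ preserves the class $O(1)$. No error of order $\mu^2$ appears, because the linear part was not expanded.

\underline{Step 3}: Iteration. We show that for every $j$ one can achieve
\begin{align}\label{induc}
R_{\rm slow}=O(\epsilon\delta^{j+2}),\qquad R_{\rm fast}=O(\delta^j).
\end{align}
For $j=0$ take $\widetilde W=W$ and $f=0$. Assume that \eqref{induc} holds for some $j$.

First replace $f$ by $f-L^{-1}R_{\rm fast}$. Here $L^{-1}$ is the inverse on $\ker\rp^*$ given by lemma \ref{bloch} for $|\ell|\le\ell_0$, and it is $0$ for $|\ell|>\ell_0$. Then $R_{\rm fast}$ becomes $O(\delta^{j+1}+\epsilon\delta^j)=O(\delta^{j+1})$. By \eqref{Rslow}, $R_{\rm slow}$ is still $O(\epsilon\delta^{j+2})$.

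Next replace $\widetilde W$ by $\widetilde W+\delta^{j+2}W'$, where
\[
\partial_\tau W'+\cJ\cH(W)W'=-\delta^{-j-2}R_{\rm slow}=O(\epsilon),\qquad W'(0)=0 .
\]
By lemma \ref{model}, $W'=O(1)$. Its second component is of the form $\nag\psi'$, since that of $R_{\rm slow}$ is. By \eqref{Rslow}, $R_{\rm slow}$ becomes $O(\epsilon\delta^{j+4})$, while $R_{\rm fast}$ changes by $O(\delta^{j+2})$. This proves \eqref{induc} for $j+1$. We conclude with \eqref{restr}.
\end{proof}

The next lemma says that the fluid particles essentially oscillate, with a displacement much smaller than the period of the bottom. This is the only place where condition (ii) is used.

\begin{mylem}\label{displ}
Let $W$ be admissible. There is a vector field $Y(t,x)$ such that, for all $s$ and $t\le T/\nu$,
\[
|Y|_{s,\infty}\lesssim\delta|\log\mu|^{1/2},\qquad \big|\partial_tY-\epsilon(E_0w)^\sharp\big|_{s,\infty}\lesssim\nu .
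\]
\end{mylem}

\begin{proof}
Let $\Pi$ be the projection on the frequencies $|D^\gamma|\ge\mu$, and set
\[
y=-\Pi\,\nag(\nag\cdot\rA\nag)^{-1}\eta .
\]
We have $\partial_\tau\eta=-\nag\cdot(\rA\nag\overline\psi+O(\epsilon))+O(\mu\epsilon)$. Hence $\partial_\tau y=\Pi w+O(\epsilon)$. The spectrum of $(1-\Pi)w$ lies in $|k_1|\le\mu$, so $|(1-\Pi)w|_{s,\infty}\lesssim\delta$ by the Cauchy--Schwarz inequality. Thus $|\partial_\tau y-w|_{s,\infty}\lesssim\delta$.

If $\gamma=1$, the Cauchy--Schwarz inequality also gives
\[
|y|_{s,\infty}\lesssim\Big(\int_{|k|\ge\mu}\frac{dk}{|k|^2(1+|k|^2)}\Big)^{1/2}|\eta|_{H^{s+1}}\lesssim|\log\mu|^{1/2}.
\]
In the other case of (ii), $v=(\mu+|D^\gamma|)^{-1}W$ solves $\partial_\tau v+\cJ\cH_0v=O(\epsilon)$. So $v$ stays bounded in $L^2$. On the frequencies $|k|\le\varrho$ this bounds $|y|_{s,\infty}$ by $C\varrho^{s+1}$, which is not yet enough. We therefore split the frequencies dyadically in $|k|\sim\varrho\ge1$ and in $|k_1|\sim\varsigma\le1$, and include $|k_1|\le\mu$ in the block $\varsigma\sim\mu$. Let $y_{\varrho,\varsigma}$ be the corresponding pieces. For any $M$,
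\[
|y_{\varrho,\varsigma}|_2\lesssim\min(1,\varsigma^{-1}\varrho^{-4M})\le\varsigma^{-1/4}\varrho^{-M}.
\]
By Bernstein's inequality $|y_{\varrho,\varsigma}|_{s,\infty}\lesssim\varsigma^{1/4}\varrho^{s+1/2-M}$, which is summable for $M$ large. The part of $y$ with $|k_1|\ge1$ is $O(1)$. Hence $|y|_{s,\infty}\lesssim1$.

In both cases $Y=\epsilon\delta^{-1}(E_0y)^\sharp$ has the required properties, since $\epsilon\delta^{-1}\le\delta$.
\end{proof}

\section{Long time estimates for the linearized water waves equations}\label{seclin}

Let $\underline U=(\uz,\underline\psi)$ be any smooth state, not necessarily a solution, with velocities $B$ and $V$. Let $a=1+\partial_tB+V\cdot\nabla B$. As in \cite{LannesJAMS}, formula \eqref{shape} shows that $d\cP(\underline U)(\zeta,\psi)=(g_1,g_2)$ is equivalent to
\begin{align}\label{lin}
\begin{cases}
\partial_t\zeta+\nabla\cdot(V\zeta)-\G[\uz]\varphi=f_1,\\
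\partial_t\varphi+V\cdot\nabla\varphi+a\zeta=f_2,
\end{cases}
\qquad \varphi=\psi-B\zeta,\quad f=(g_1,\ g_2-Bg_1).
\end{align}
In this section $U=(\zeta,\varphi)$, and $r$ is a sufficiently large fixed integer.

\begin{myhyp}\label{hyplin}
The real functions $\uz,V,a,Y$ are $C^1$ on $[0,T/\nu]$ with values in every $W^{s,\infty}$. They satisfy
\begin{gather*}
|\uz|_{r,\infty}+|V|_{r,\infty}\lesssim\epsilon,\qquad
|\partial_t(\uz,V,a)|_{r,\infty}+|a-1|_{r,\infty}+|V-\partial_tY|_{r,\infty}\lesssim\nu,\\
|Y|_{s,\infty}\lesssim\delta|\log\mu|^{1/2},\qquad|\partial_tY|_{s,\infty}\lesssim1\qquad\text{for all }s.
\end{gather*}
We set $M(s)=1+\sup_t|(\uz,V,a)|_{s,\infty}$.
\end{myhyp}

Since $\nabla V$ has size $\epsilon$, the standard energy estimate only gives a factor $e^{CT/\delta}$ at the time $T/\nu$.

\subsection{Almost conservation of the wave action}

\begin{mypp}\label{action}
Assume hypotheses \ref{hyplin}, with $\mu$ small. There are norms $\mathcal E_t$, uniformly equivalent to $|\cdot|_{X^0}$, such that the smooth solutions of \eqref{lin} satisfy
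\[
\frac{d}{dt}\mathcal E_t(U)\lesssim\nu\,\mathcal E_t(U)+|f|_{X^0}.
\]
For $f\in C([0,T/\nu];X^\infty)$ there is a unique solution in $C^1([0,T/\nu];X^\infty)$ with $U(0)=0$.
\end{mypp}

\begin{proof}
We write $\cO^m(\varsigma)$ for the operators $H^\sigma\to H^{\sigma-m}$ of norm at most $C\varsigma$. We write $\Psi^m(\varsigma)$ for the sums of a pseudodifferential operator with symbol of size $\varsigma$ in $S^m_{1,0}$ and of an element of $\cO^{-10}(\varsigma)$. In the class $\Psi$, a commutator with a scalar operator gains one order. The proof uses finitely many seminorms and a bounded range of $\sigma$, and this fixes $r$. Note that $\epsilon^2\le\nu$.

\underline{Step 1}: Reformulation. Let $\Gamma=\G_0^{1/2}$ and $u=(\zeta,\Gamma\varphi)$. By lemma \ref{flat}, $|u|_{H^{-1/4}}$ is equivalent to $|U|_{X^0}$. Let $\G_1=-\nabla\cdot\uz\nabla-\G_0\uz\G_0$ and $\G_{\ge2}=\G[\uz]-\G_0-\G_1$. Then \eqref{lin} reads
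\begin{align}\label{linu}
\partial_tu+i\cD(1+K_1+K_2)u=(f_1,\Gamma f_2),\qquad \cD=\Gamma\Sigma,\qquad\Sigma=\begin{pmatrix}0&i\\-i&0\end{pmatrix},
\end{align}
with the symmetric operators
\[
K_1=\begin{pmatrix}0&V\cdot\nabla\Gamma^{-1}\\(V\cdot\nabla\Gamma^{-1})^*&\Gamma^{-1}\G_1\Gamma^{-1}\end{pmatrix},\qquad
K_2=\begin{pmatrix}a-1&0\\0&\Gamma^{-1}\G_{\ge2}\Gamma^{-1}\end{pmatrix}.
\]
Let $\omega\ge1/2$ be smooth, even, constant near $0$, and such that $\omega(\xi)=|\xi|$ for $|\xi|\ge1$. Set $\Omega=\omega(\Gamma)$ and $\Omega_\flat=\omega(G_\flat^{1/2})$, where $G_\flat=|D|\tanh|D|$. The Fourier multiplier $\Omega_\flat$ is elliptic of order $1/2$. By lemma \ref{flat}, the operators
\[
\Omega^{\pm1}-\Omega_\flat^{\pm1},\qquad\Gamma-\Omega,\qquad\nabla(\Gamma^{-1}-\Omega^{-1})=\nabla\Gamma^{-1}(1-\Gamma\Omega^{-1})
\]
are regularizing.

In $D\cdot\uz D-G_\flat\uz G_\flat$ the symbols of order two and one cancel. Hence $\Gamma^{-1}\G_1\Gamma^{-1}\in\Psi^{-1}(\epsilon)$, and
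\begin{align}\label{K1}
K_1-(V\cdot D)\Omega_\flat^{-1}\Sigma\in\Psi^{-1/2}(\epsilon),\qquad \cD K_1-V\cdot D\in\Psi^0(\epsilon).
\end{align}
By lemma \ref{DN} and Cauchy's estimates, $\G_{\ge2}$ satisfies \eqref{adest} with an additional factor $\epsilon^2$, and $\partial_t\G_{\ge2}$ with a factor $\nu$. So $\Gamma^{-1}\G_{\ge2}\Gamma^{-1}-\Omega_\flat^{-1}\G_{\ge2}\Omega_\flat^{-1}\in\cO^{-10}(\nu)$, and
\begin{align}\label{K2}
K_2,\quad\partial_tK_2,\quad[\nabla,K_2],\quad[V\cdot D,K_2]\ \in\ \cO^0(\nu).
\end{align}
Let $\mathrm T_y$ be the translation by $y$. Up to an additive constant, $\Omega_\flat=\int k(y)(\mathrm T_y-1)\,dy$ with $\int|y||k(y)|\,dy<\infty$. By \eqref{K2}, $[\mathrm T_y,K_2]\in\cO^0(\nu|y|)$. Hence $[\Omega,K_2]\in\cO^0(\nu)$, and
\begin{align}\label{K2bis}
[\Omega^{-1},K_2]=-\Omega^{-1}[\Omega,K_2]\Omega^{-1}\in\cO^{-1}(\nu).
\end{align}

\underline{Step 2}: The corrector. At high frequencies $(\Omega^{-1}u,u)$ is the energy divided by the frequency, that is, the wave action. Let $F(\xi)=\xi/\omega(\xi)$, so that $F(\cD)=\cD\Omega^{-1}$. The key point is that $F=\pm1$ for $\pm\xi\ge1$. We construct a symmetric operator $C_1$, linear in $K_1$, such that
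\begin{align}\label{homol}
[\cD,C_1]=[F(\cD),K_1],\qquad C_1\in\Psi^{-1}(\epsilon)+\cO^{-3/2}(\epsilon).
\end{align}
Let $\vartheta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set $\Pi_\pm=\frac12(1\pm\Sigma)\vartheta(\Gamma)$. Then $F(\cD)\Pi_\pm=\pm\Pi_\pm$ and $\cD\Pi_\pm=\pm\Omega\Pi_\pm$. We decompose
\[
K_1=K^0+\Pi_+K_1\Pi_++\Pi_-K_1\Pi_-+J+J^*,\qquad K^0=K_1-\vartheta(\Gamma)K_1\vartheta(\Gamma),\quad J=\Pi_+K_1\Pi_- .
\]
The two terms $\Pi_\pm K_1\Pi_\pm$ commute with $F(\cD)$ and need no correction.

Since $1-\vartheta(\Gamma)$ is regularizing, $K^0\in\cO^{-10}(\epsilon)$. Write $F'(\xi)=\int\rho(y)e^{iy\xi}dy$. The function $\rho$ is in the Schwartz class, because $F'\in C_c^\infty$. Set
\[
C^0=\int_\R\rho(y)\int_0^1e^{i\theta y\cD}K^0e^{i(1-\theta)y\cD}\,d\theta\,dy .
\]
This operator is symmetric. It belongs to $\cO^{-10}(\epsilon)$, since $e^{iy\cD}$ is uniformly bounded on each $H^\sigma$. Moreover
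\[
[\cD,C^0]=\int_\R\rho(y)\frac{[e^{iy\cD},K^0]}{iy}\,dy=[F(\cD),K^0].
\]

Finally, $[F(\cD),J]=2J$. Since $(1+\Sigma)\Sigma(1-\Sigma)=0$, \eqref{K1} gives $J\in\Psi^{-1/2}(\epsilon)$. So $J'=\Omega^{-1}[\Omega,J]\in\Psi^{-3/2}(\epsilon)$. Set
\[
C^+=\Omega^{-1}J+\int_0^\infty e^{-y\Omega}J'e^{-y\Omega}\,dy\ \in\ \Psi^{-1}(\epsilon)+\cO^{-3/2}(\epsilon).
\]
The integral converges because $\Omega\ge1/2$. The operator $C^+$ has a factor $\Pi_+$ on the left and $\Pi_-$ on the right. Hence
\[
[\cD,C^+]=\Omega C^++C^+\Omega=J+\Omega^{-1}J\Omega+J'=2J .
\]
Thus $C_1=C^0+C^++(C^+)^*$ satisfies \eqref{homol}. It is linear in $(\uz,V)$, so $\partial_tC_1\in\cO^{-1}(\nu)$.

\underline{Step 3}: The estimate. Set
\[
C_2=\tfrac12(\Omega^{-1}K_2+K_2\Omega^{-1}),\qquad P=\Omega^{-1}+C_1+C_2,\qquad \mathcal E_t(U)=(Pu,u)^{1/2}.
\]
For $\epsilon$ small, $\mathcal E_t(U)$ is equivalent to $|u|_{H^{-1/4}}$. Also $\partial_tP\in\cO^{-1/2}(\nu)$. By \eqref{linu}, it remains to prove that
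\[
(1+K_1+K_2)\cD P-P\cD(1+K_1+K_2)\in\cO^{-1/2}(\nu).
\]
This operator is the sum of
\begin{align*}
I_1&=[K_1,F(\cD)]+[\cD,C_1],\\
I_2&=(1+K_2)\cD(\Omega^{-1}+C_2)-(\Omega^{-1}+C_2)\cD(1+K_2),\\
I_3&=K_2\cD C_1-C_1\cD K_2,\\
I_4&=K_1\cD(C_1+C_2)-(C_1+C_2)\cD K_1 .
\end{align*}
\begin{itemize}
\item $I_1=0$ by \eqref{homol}.
\item By \eqref{K2bis}, both terms of $I_2$ equal $(1+K_2)F(\cD)(1+K_2)$ modulo $\cO^{-1/2}(\nu)$.
\item $I_3\in\cO^{-1/2}(\epsilon\nu)$, because $C_1\in\cO^{-1}(\epsilon)$.
\item By \eqref{K1} and its adjoint, $I_4=[V\cdot D,C_1+C_2]$ modulo $\cO^{-1/2}(\epsilon^2)$. By \eqref{K2}, $[V\cdot D,C_2]\in\cO^{-1/2}(\nu)$. The commutator of $V\cdot D$ with each of the two parts of $C_1$ in \eqref{homol} is in $\cO^{-1/2}(\epsilon^2)$.
\end{itemize}
This proves the estimate.

\underline{Step 4}: Existence. We fix the parameters. By \eqref{K1}, the operator in \eqref{linu} is $\partial_t+V\cdot\nabla+i\cD(1+K_2)$ plus an operator of order zero. By lemma \ref{DN}, the iterated commutators of $K_2$ with smooth vector fields have order zero. So the energies $((1+K_2)\partial^\alpha u,\partial^\alpha u)$ give $H^s$ estimates without loss. These persist, uniformly in $\iota\in(0,1]$, when $-\iota\Delta u$ is added to the left side of \eqref{linu}. We obtain the solution by letting $\iota\to0$.
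\end{proof}

\subsection{Higher order estimates}

We now commute \eqref{lin} with vector fields which follow the displacement $Y$. They do not commute with $\G[\uz]$, but the errors are of lower order and only cost powers of $\nu$.

\begin{mypp}\label{high}
Assume hypotheses \ref{hyplin} and let $s\ge1$ be an integer. For $\mu$ small, the solution of \eqref{lin} with $U(0)=0$ satisfies
\[
\sup_{t\le T/\nu}|U|_{X^s}\le\nu^{-2s-3}\sup_{t\le T/\nu}\big(|f|_{X^s}+M(s+r)|f|_{X^0}\big).
\]
\end{mypp}

\begin{proof}
Let $Z_j=e_j+\partial_jY$ for $j=1,2$. A vector field $Z$ acts on $U$ by
\[
ZU=\big(\nabla\cdot(Z\zeta),\ Z\cdot\nabla\varphi\big).
\]
Let $Z^I$ be a product of $s$ of the operators $Z_1,Z_2$. Since $Y$ tends to zero in every $W^{k,\infty}$, the quantity
\[
e_s=\mathcal E_t(U)+\sum_I\mathcal E_t(Z^IU)
\]
is equivalent to $|U|_{X^s}$ for $\mu$ small. The function $Z^IU$ solves \eqref{lin} with the source $Z^If$ plus three commutators. We estimate them in $X^0$. We use that $W^{1,\infty}$ functions multiply $H^{\pm1/4}$, and the interpolation inequalities in the scales $W^{k,\infty}$ and $X^k$.

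\underline{Step 1}: The transport terms. Their commutator with $Z_j$ is the action of the vector field
\[
\widetilde Z_j=\partial_j(\partial_tY-V)+V\cdot\nabla\partial_jY-\partial_jY\cdot\nabla V .
\]
By hypotheses \ref{hyplin}, $|\widetilde Z_j|_{1,\infty}\lesssim\nu|\log\mu|^{1/2}$ and $|\widetilde Z_j|_{k,\infty}\lesssim M(k+1)$. So the commutator with $Z^I$ is bounded by
\[
\sum_j\sum_{k=0}^s|\widetilde Z_j|_{s-k+1,\infty}|U|_{X^k}\lesssim\nu|\log\mu|^{1/2}|U|_{X^s}+M(s+r)|U|_{X^0}.
\]

\underline{Step 2}: The terms $a\zeta$ and $\G[\uz]\varphi$. The first one produces a differential operator of order $s-1$ acting on $\zeta$, which we measure in $H^{1/4}$. The second one produces commutators of $\G[\uz]$ with $s-k\ge1$ vector fields, applied to $k$ derivatives of $\varphi$. We measure them in $H^{-1/4}$, using \eqref{adest} with $\sigma=1/4$. Both contributions are bounded by
\[
\sum_{k=0}^{s-1}M(s-k+2)|U|_{X^{k+1/2}}\lesssim|U|_{X^{s-1/2}}+M(s+r)|U|_{X^0}.
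\]

\underline{Step 3}: Conclusion. We have $|U|_{X^{s-1/2}}\lesssim\nu|U|_{X^s}+\nu^{1-2s}|U|_{X^0}$. Proposition \ref{action} then gives
\[
\frac{de_s}{dt}\lesssim\nu|\log\mu|^{1/2}e_s+|f|_{X^s}+\big(\nu^{1-2s}+M(s+r)\big)|U|_{X^0}.
\]
It also gives $\sup|U|_{X^0}\lesssim\nu^{-1}\sup|f|_{X^0}$. The result follows from Gronwall's lemma, because $Ce^{CT|\log\mu|^{1/2}}\le\nu^{-1}$ for $\mu$ small.
\end{proof}

\section{Justification of the full dispersion model}\label{secNM}

\begin{proof}[Proof of theorem \ref{main}]
On $[0,T/\nu]$ we use the norms
\[
\|R\|_k=\sum_{j\le2}\sup_t|\partial_t^jR|_{X^k},\qquad\|g\|'_k=\sum_{j\le1}\sup_t|\partial_t^jg|_{X^{k+6}} .
\]
Fix an integer $m\ge\max(s+3,r+20)$, and set
\[
s_1=9m+6,\qquad q=4m+2,\qquad\Theta=\nu^{-2s_1-14},\qquad\theta_0=8\Theta^3,\qquad\theta_{j+1}=\theta_j^{3/2}.
\]
Since $\nu\ge\delta^{2k_0+1}$, there is $n\ge s_1+m$, depending only on $m$ and $k_0$, such that $\delta^{n-1}\le\theta_0^{-q}$. Let $U_\app$ be given by proposition \ref{approx} for this $n$, and set $\Phi(R)=\cP(U_\app+R)$. Below, $\mu$ is small enough to absorb all constants.

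\underline{Step 1}: Tame estimates. Let $R$ be smooth with $\|R\|_m\le\nu$. By proposition \ref{approx}, \eqref{restr} and lemma \ref{displ}, the state $U_\app$ satisfies hypotheses \ref{hyplin}. Adding $R$ changes $\uz$, $B$, $V$ and their first two time derivatives by at most $C\nu$ in $W^{r+1,\infty}$. So $U_\app+R$ satisfies hypotheses \ref{hyplin} too, with the same $Y$ and with constants independent of $R$.

By \eqref{tame}, \eqref{shape} and the usual product and composition estimates, for $k\le s_1$,
\begin{align}\label{NM1}
\|\Phi(R)\|'_k\le\Theta(1+\|R\|_{k+m}),\quad\|d\Phi(R)v\|'_0\le\Theta\|v\|_m,\quad\|d^2\Phi(R)(v,v)\|'_0\le\Theta\|v\|_m^2 .
\end{align}
The same estimates give $M(k+5+r)\lesssim1+\|R\|_{k+m}$.

We solve $d\Phi(R)v=g$, $v(0)=0$, by \eqref{lin} and proposition \ref{high} at the level $k+5$. The changes of source and of unknown in \eqref{lin} cost at most one derivative each. The two time derivatives of $v$ are read from the equation and cost at most two derivatives each. So, for $k\le s_1$,
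\begin{align}\label{NM2}
\|v\|_k\le\Theta\big(\|g\|'_k+\|R\|_{k+m}\|g\|'_0\big).
\end{align}

\underline{Step 2}: Iteration. Let $R_0$ be smooth and independent of time, with norm at most $\mu^n$ in $H^n\times\dot H^{n+1}$. Let $S_j$ be the projection on the frequencies $(1+|D|^2)^{1/2}\le\theta_j$. Define
\[
d\Phi(R_j)v_j=-\Phi(R_j),\qquad v_j(0)=0,\qquad R_{j+1}=R_j+S_jv_j .
\]
We prove by induction that
\begin{align}\label{NM3}
\|\Phi(R_j)\|'_0\le\theta_j^{-q},\qquad1+\|R_j\|_{s_1+m}\le\theta_j^{2m+2},\qquad\|R_j\|_m\le\theta_0^{-1}+\sum_{i<j}\theta_i^{-1}.
\end{align}
This holds for $j=0$ by the choice of $n$. Assume that it holds for some $j$. The last bound gives $\|R_j\|_m\le\nu^2$, so \eqref{NM1} and \eqref{NM2} yield
\[
\|v_j\|_0\le2\Theta\theta_j^{-q},\qquad\|v_j\|_{s_1}\le2\Theta^2\theta_j^{2m+2}.
\]
It follows that $\|S_jv_j\|_m\le2\Theta\theta_j^{m-q}\le\theta_j^{-1}$, and that
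\[
1+\|R_{j+1}\|_{s_1+m}\le\theta_j^{2m+2}(1+2\Theta^2\theta_j^m)\le\theta_j^{3m+3}=\theta_{j+1}^{2m+2}.
\]
Finally, Taylor's formula gives
\begin{align*}
\|\Phi(R_{j+1})\|'_0&\le\Theta\|(1-S_j)v_j\|_m+\Theta\|S_jv_j\|_m^2\\
&\le2\Theta^3\theta_j^{3m+2-s_1}+4\Theta^3\theta_j^{2m-2q}\le\theta_j^{-6m-3}=\theta_{j+1}^{-q}.
\end{align*}
This proves \eqref{NM3}.

\underline{Step 3}: Conclusion. The sequence $R_j$ converges for $\|\cdot\|_m$ to some $R$, with
\[
\Phi(R)=0,\qquad R(0)=R_0,\qquad\|R\|_m\le\nu^2\le\epsilon\mu .
\]
So $U=U_\app+R$ solves \eqref{WW}. Estimate \eqref{error} follows from proposition \ref{approx}, \eqref{restr} and the Sobolev embedding. The choice $R_0=0$ gives the first assertion of the theorem, and the other choices give the second one.
\end{proof}

\section{Justification of the classical long wave models}\label{secother}

\subsection{Boussinesq system}

\begin{proof}[Proof of corollary \ref{corB}]
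The matrix $A$ is even, bounded, and smooth near $0$. So $|A(\ell)-A_0-A_2(\ell)|\lesssim|\ell|^4$ on $\R^2$. Also $|\tanh\ell_j-\ell_j|\le|\ell|^3$. On an $O(1)$ family, the substitution \eqref{Bouss} therefore changes \eqref{WB} by $O(\mu^2)=O(\mu\epsilon)$. Hence $W$ is admissible.
\end{proof}

\subsection{Kadomtsev--Petviashvili equation}

\begin{proof}[Proof of corollary \ref{corKP}]
We take $\epsilon=\mu$ and $\gamma=\delta$, and we write $\partial_j=\partial_{X_j}$. As in the flat case \cite{LS}, we go through a weakly transverse system. Let $W=(\eta,w)$ solve \eqref{WB} with data $(\alpha,\,c^{-1}\nag\partial_1^{-1}\alpha)|_{S=0}$. These data satisfy (ii), because $|D^\gamma|\ge|D_{X_1}|$.

Let $\Pi_j$ be the projection on $|k_1|\ge1/j$ and $\alpha_j=\Pi_j\alpha$. By \eqref{KP}, $\alpha$ is $C^1$ and $\alpha_j$ is $C^2$ in time, with values in $H^\infty$. Define $W_j=(\eta_j,w_j)$ by
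\[
\psi_j=c^{-1}(\partial_1^{-1}\alpha_j)(\epsilon\tau,\ X_1-c\tau,\ X_2-\delta c'\tau),\qquad w_j=\nag\psi_j,\qquad\eta_j=-\partial_\tau\psi_j-\epsilon\,w_j\cdot\rN w_j .
\]
The second equation of \eqref{WB} holds exactly. Let $O_j$ denote a bound in $H^4$, uniform in $\tau$, with a constant depending on $j$. In the moving variables, $W_j=(\alpha_j,c^{-1}\alpha_je_1)+O_j(\delta)$. Moreover
\begin{align*}
\nag\cdot\rA\nag\psi_j&=(c\partial_1+\delta c'\partial_2)^2\psi_j+\epsilon\Big(\frac{\det A_0}{c^2}\partial_2^2+b\,\partial_1^4\Big)\psi_j+O_j(\epsilon\delta),\\
\partial_\tau^2\psi_j&=(c\partial_1+\delta c'\partial_2)^2\psi_j-2\epsilon\,\partial_S\alpha_j+O_j(\epsilon\delta).
\end{align*}
The quadratic terms in the first equation of \eqref{WB}, including the one in $\partial_\tau\eta_j$, add up to $\frac{3\beta_{11}}{2c}\epsilon\,\partial_1(\alpha_j^2)+O_j(\epsilon\delta)$. By \eqref{KP}, the remainder in this equation is
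\[
\epsilon\rho_j+O_j(\epsilon\delta),\qquad\rho_j=\frac{3\beta_{11}}{2c}\,\partial_1\big(\alpha_j^2-\Pi_j(\alpha^2)\big).
\]
As $j\to\infty$, $\rho_j\to0$ and $\alpha_j\to\alpha$ in $C([0,T];H^4)$.

Take $j$ large, and then $\mu$ small. The third point of lemma \ref{model} and a continuity argument give
\[
|W-W_j|_{H^3}\le o_j+C_j\delta\qquad\text{on }[0,T/\epsilon],
\]
where $o_j$ is independent of $\mu$ and tends to $0$. By the first point of lemma \ref{model}, $W$ is admissible on this interval. Letting $\mu\to0$ and then $j\to\infty$, we get
\[
\sup_{\tau,X}\big|\eta(\tau,X)-\alpha(\epsilon\tau,\ X_1-c\tau,\ X_2-\delta c'\tau)\big|\longrightarrow0 .
\]
Since $\rp\eta=\eta+O(\delta)$, theorem \ref{main} completes the proof.
\end{proof}

\appendix
\section{Technical tools}

An operator is regularizing if it maps $H^{-s}$ to $H^s$ for every $s$. We recall that $G_\flat=|D|\tanh|D|$ and $\Gamma=\G_0^{1/2}$.

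\begin{mylem}\label{flat}
\begin{enumerate}
\item $\G_0-G_\flat$ is regularizing. So is $g(\G_0)-g(G_\flat)$, for every smooth symbol $g$ on $\R$ of order less than one.
\item If $g$ is bounded, $g(\G_0)$ has norm at most $C_\sigma\sup|g|$ on $H^\sigma$. It is regularizing if $g$ also has compact support.
\item $\Gamma$ is an isomorphism from $\dot H^{\sigma+1/2}$ to $H^\sigma$, for every $\sigma\in\R$.
\end{enumerate}
\end{mylem}

\begin{proof}
The Dirichlet energy is monotone with respect to the domain. Hence
\[
G_\flat\le\G_0\le|D|\tanh(h_{\max}|D|),
\]
which is point 3 for $\sigma=0$.

Consider the difference of the harmonic extensions of $\psi$ which define $\G_0$ and $G_\flat$. It is harmonic in $-1<z<0$ and vanishes at $z=0$. By odd reflection and interior estimates, $\G_0-G_\flat$ maps $\dot H^{1/2}$ to every $H^s$. By symmetry and interpolation it is regularizing. It follows that $(1+\G_0)^\sigma$ is an isomorphism from $H^\sigma$ to $L^2$, first for integers $\sigma$ and then for all $\sigma$. This gives point 2.

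If $g$ has order less than one, then $g'(\xi)=\int\rho(y)e^{iy\xi}dy$ with $\rho\in L^1$. Point 1 follows from Duhamel's formula
\[
g(\G_0)-g(G_\flat)=\int_\R\rho(y)\int_0^1e^{i\theta y\G_0}(\G_0-G_\flat)e^{i(1-\theta)yG_\flat}\,d\theta\,dy .
\]

The bound $|\Gamma\psi|_{H^\sigma}\lesssim|\nabla\psi|_{H^{\sigma-1/2}}$ is now clear on the frequencies $|D|\ge1$. On $|D|\le1$ it follows from
\[
|\Gamma\psi|_{H^\sigma}\lesssim|\Gamma\psi|_2+|\G_0\psi|_{H^\sigma}\lesssim|\nabla\psi|_2 .
\]
The converse bound is clear on the spectral subspace $\G_0\ge1$. On $\G_0\le1$ it follows from
\[
|\nabla\psi|_{H^{\sigma-1/2}}\lesssim|\nabla\psi|_{H^{-1/2}}+|G_\flat\psi|_{H^\sigma}\lesssim|\Gamma\psi|_2+|\G_0\psi|_{H^\sigma}\lesssim|\Gamma\psi|_{H^\sigma}.\qedhere
\]
\end{proof}

For a vector field $Z$ on $\R^2$ we set $(\ad_Z\G)\psi=\nabla\cdot(Z\,\G\psi)-\G(Z\cdot\nabla\psi)$. The next lemma needs no regularity of the bottom, and no decay of $\zeta$.

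\begin{mylem}\label{DN}
There is $c_0>0$ such that $\G[\zeta]$ extends analytically to complex $\zeta$ with $|\zeta|_{1,\infty}\le c_0$. For $j,k\in\mathbb N$ and $|\sigma|\le k$,
\begin{multline}\label{adest}
\Big|\int\psi'\,(\ad_{Z_1}\cdots\ad_{Z_j}\G[\zeta])\psi\Big|\\
\lesssim(1+|\zeta|_{j+k+1,\infty})\prod_{i=1}^j|Z_i|_{j+k,\infty}\ |\nabla\psi|_{H^{\sigma-1/2}}\,|\nabla\psi'|_{H^{-\sigma-1/2}} .
\end{multline}
If $|\zeta|_{2,\infty}\le c_0$ and $s\in\mathbb N$, then
\begin{align}\label{tame}
|\G[\zeta]\psi|_{H^s}\lesssim|\nabla\psi|_{H^s}+|\zeta|_{s+2,\infty}|\nabla\psi|_2 .
\end{align}
\end{mylem}

\begin{proof}
Let $P$ be a complex symmetric matrix field on the domain at rest, with $\|P-I\|_\infty\le1/2$. Let $\mathsf G(P)$ be the Dirichlet-to-Neumann form associated with $\int P\nabla_{x,z}\phi\cdot\nabla_{x,z}\phi'$. Let $\phi_0$ be the harmonic extension of $\psi$, and let $\mathsf P$ be the orthogonal projection on the gradients of functions vanishing at $z=0$. The solution of the elliptic problem is given by
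\[
\nabla_{x,z}\phi=\big(1+\mathsf P(P-I)\big)^{-1}\nabla_{x,z}\phi_0 .
\]
So $\mathsf G$ is analytic in $P\in L^\infty$, with values in the symmetric forms on $\dot H^{1/2}$, and all its differentials are bounded.

Let $\varrho(z)$ be smooth, equal to $1$ near $0$, and supported in $z>-1/2$. The map $(x,z)\mapsto(x,z+\varrho(z)\zeta(x))$ shows that $\G[\zeta]=\mathsf G(P_\zeta)$, where
\[
P_\zeta=\begin{pmatrix}(1+\varrho'\zeta)I&-\varrho\nabla\zeta\\-\varrho\nabla\zeta^T&\dfrac{1+\varrho^2\nabla\zeta\cdot\nabla\zeta}{1+\varrho'\zeta}\end{pmatrix}.
\]
The flow of the horizontal field $\widetilde Z=\varrho(z)Z(x)$ preserves the domain at rest and its top, and it is the identity near the bottom. We change variables by this flow and differentiate at time zero. This gives
\[
\ad_Z\mathsf G(P)=d\mathsf G(P)(\mathcal L_ZP),\qquad\mathcal L_ZP=\nabla\cdot(\widetilde ZP)-(\partial\widetilde Z)P-P(\partial\widetilde Z)^T,
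\]
where $\partial\widetilde Z$ is the Jacobian matrix.

By induction, $\ad_{Z_1}\cdots\ad_{Z_j}\G[\zeta]$ is a sum of terms $d^l\mathsf G(P_\zeta)(P_1,\dots,P_l)$. Each $P_i$ is obtained from $P_\zeta$ by applying some of the $\mathcal L_{Z}$, and each vector field is used once. Interpolation in the scale $W^{k,\infty}$ gives \eqref{adest} for $k=0$.

For $\sigma=k$, the low frequencies of $\psi'$ are covered by the case $k=0$. We write the high frequencies as $\sum_{|\alpha|=k}\partial^\alpha\psi'_\alpha$ and integrate by parts. This produces at most $k$ further commutators, with constant vector fields. The case $\sigma=-k$ follows by symmetry, and the others by interpolation.

Finally, the Leibniz rule and \eqref{adest} with $\sigma=1/2$ give
\[
|\G[\zeta]\psi|_{H^s}\lesssim\sum_{j\le s}(1+|\zeta|_{j+2,\infty})|\nabla\psi|_{H^{s-j}},
\]
and \eqref{tame} follows by interpolation.
\end{proof}

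\begin{mypp}[Shape derivative]
Let $\zeta,\dot\zeta,\nabla\psi\in H^\infty$, with $|\zeta|_{1,\infty}\le c_0$. Then
\begin{align}\label{shape}
d\G[\zeta](\dot\zeta)\psi=-\G[\zeta](B\dot\zeta)-\nabla\cdot(V\dot\zeta).
\end{align}
\end{mypp}

\begin{proof}
This formula is due to Lannes \cite{LannesJAMS}. For bottoms without regularity and $\psi\in H^\infty$, see \cite[Section 2]{ABZ}. It extends to $\nabla\psi\in H^\infty$ by density and lemma \ref{DN}.
\end{proof}

\end{document}
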